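# Ground states of spherical spin glasses form a tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider every spherical mixed $p$-spin model that is not quadratic, with no genericity or evenness assumption and no perturbation. We prove that all near-ground states are ultrametric, and that their possible overlaps are exactly the contact points of the Jagannath–Tobasco obstacle problem. At positive temperature, violations of ultrametricity have exponentially small Gibbs probability. At zero field we determine exactly when temperature chaos is exponential. Finally, the overlap distribution converges to the Crisanti–Sommers minimizer, symmetrized if the model is even.

## 1. Results

Let $\xi(t)=\sum_{p\ge1}\gamma_p^2t^p$ have radius of convergence greater than $1$. With i.i.d. standard Gaussian couplings, define on the unit ball of $\mathbb R^N$
$$H=\sum_pH_p,\qquad H_p(x)=\frac{\gamma_p}{\sqrt N}\sum J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \mathbb EH(x)H(y)=\frac{\xi(x\cdot y)}N .$$
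The Gibbs measure $G_\beta$ on the unit sphere has density proportional to $e^{N\beta H}$. Call $p\ge2$ *active* if $\gamma_p\neq0$. **We assume throughout that some $p\ge3$ is active.** The model is *even* if $\gamma_p=0$ for all odd $p$, including the external field $p=1$. The abbreviation w.o.p. means "with probability at least $1-e^{-cN}$ for some $c>0$ and all large $N$".

Let $E(q)=\lim\mathbb E\max_{|x|^2=q}H$. A *$\delta$-ground state of level $q$* is a point with $|x|^2=q$ and $H(x)\ge E(q)-\delta$. Jagannath and Tobasco [JT] proved that
$$E(q)=\max\Big\{\int_0^q\sqrt{\eta''}:\ \eta\text{ convex},\ \eta\ge\xi,\ \eta'(0)=0,\ \eta(q)=\xi(q)\Big\}.$$
Let $T_q=\{\eta=\xi\}\subset[0,q]$ be the contact set of the unique maximizer, and put $T_0=\{0\}$.

For a probability measure $\mu$ on $[0,1]$ write $\hat\mu(t)=\int_t^1\mu[0,s]\,ds$. The limiting free energy is the minimum of the Crisanti–Sommers functional [T1, C1]
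$$\mathcal P(\mu)=\frac12\Big[\beta^2\xi'(0)\hat\mu(0)+\int_0^1\Big(\beta^2\xi''\hat\mu+\frac1{\hat\mu}-\frac1{1-t}\Big)dt\Big].$$
The unique minimizer $\mu_\beta$ is characterized [T1, Prop. 2.1] by being supported on the set of minimizers in $[0,1)$ of $t\mapsto\int_0^t\int_0^s(\beta\hat\mu_\beta)^{-2}-\xi(t)$. Call this set $S_\beta$.

**Definition.** A symmetric matrix $Q$ is a *tree matrix* for sets $A_1,\dots,A_n\subset[0,1]$ if, for distinct indices,
$$Q_{ij}\in A_i\cap A_j,\qquad Q_{ij}\ge\min(Q_{ik},Q_{kj}).$$
If $\xi$ is even, we also admit the matrices $(\epsilon_i\epsilon_jQ_{ij})$ with $\epsilon_i=\pm1$.

**Theorem 1 (ground states).** Let $q_1,\dots,q_n\in[0,1]$. Assume either that they lie in a common $T_q$ (for instance, that they are equal), or that $\gamma_1=0$ and at least two $p$ are active. Let $\mathcal T$ be the set of tree matrices for $(T_{q_i})$ with diagonal $(q_i)$.

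(a) For each $\varepsilon>0$ there is $\delta>0$ such that, w.o.p., every tuple of $\delta$-ground states of levels $q_i$ has Gram matrix within $\varepsilon$ of $\mathcal T$.

(b) For each $Q\in\mathcal T$ and $\delta>0$, w.o.p. some such tuple has Gram matrix $Q$.

**Theorem 2 (exponential ultrametricity).** Let $\beta_1,\dots,\beta_n>0$. Assume either that they are equal, or that $\gamma_1=0$ and at least two $p$ are active. Let $\mathbf G=\bigotimes_iG_{\beta_i}$, and let $\mathcal T$ be the set of tree matrices for $(S_{\beta_i})$ with unit diagonal. Fix $\varepsilon>0$.

(a) For some $c>0$, w.o.p. $\mathbf G(\operatorname{dist}(\mathrm{Gram},\mathcal T)>\varepsilon)\le e^{-cN}$.

(b) For each $Q\in\mathcal T$, w.o.p. $\mathbf G(\|\mathrm{Gram}-Q\|\le\varepsilon)\ge e^{-\varepsilon N}$.

In particular, in a non-pure model without field, samples at $\beta$ and $\beta'$ are nearly orthogonal outside an exponentially small event if and only if $S_\beta\cap S_{\beta'}=\{0\}$. By Lemmas 2 and 8 below, a common point $r>0$ forces $\beta\hat\mu_\beta=\beta'\hat\mu_{\beta'}$ on $[0,r]$.

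**Theorem 3 (overlap law).** Under $\mathbb EG_\beta^{\otimes\infty}$, the array $(\sigma^a\cdot\sigma^b)_{a\ne b}$ converges in law to the overlap array of the Ruelle cascade with overlap distribution $\mu_\beta$. If $\xi$ is even, the entries of the limit are multiplied by $\epsilon_a\epsilon_b$, for independent fair signs $\epsilon_a$.

The theorems also hold with a deterministic field $\gamma_1u\cdot x$, $|u|=1$. Indeed, after a rotation this field is w.o.p. uniformly close to $H_1$, which transfers every exponential-scale statement. Section 7 never integrates by parts in $H_1$.

The standing assumption cannot be dropped. For $\xi=t^2$, near-ground states fill a high-dimensional sphere, and Theorem 2 fails as well [PT].

### Previous work

*Ultrametricity in the limit.* Panchenko [P1, P2] proved ultrametricity and the overlap law for generic or perturbed models. Aronow and Lopatto [AL] recently removed the perturbation for even Ising models. These theorems concern limiting laws, and give no exponential bound and no statement about all near-ground states. For spherical models, convergence of the overlap law to $\mu_\beta$ is stated as a conjecture in [JT].

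*The exponential scale.* Franz, Parisi and Virasoro [FPV] predicted, for the SK model, that violating ultrametricity has an extensive free energy cost. Talagrand proposed proving this through bounds for coupled replicas [T2, §15.7]. Formulas for coupled even models are known [P3, K], but as discussed in [P3], it remained unclear whether the cost is positive. Panchenko and Talagrand [PT] obtained partial results for pure spherical models. The Gibbs measure is understood at low temperature for pure and nearly pure models [S1, BSZ]. Temperature chaos was known for certain classes [CP, BSZ], and Rizzo [R] predicted ultrametricity across temperatures.

*Ground states.* The relative positions of near-ground states are asked about in [JT]. Trees of such states were constructed in [S2, HS], so the parts (b) are essentially known at a single temperature. Exclusion of overlaps, even for pairs, had been established only in special phases [AC, AZ]; see [AMS, §2.2].

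The main new statements are Theorems 1(a), 2(a) and 3.

### Method

We order Gram matrices of ground states by ancestry and take a maximal chain. We show that the overlap of two states changes along the chain only while the states coincide up to sign. On the continuous part of the chain this is a random matrix fact. Across a gap it follows from a matrix Dyson equation and the concavity of the optimizer of [JT].

### Standard tools

For tuples $x=(x^i)_{i\le n}$ and $y$, put $R(x,y)=(x^i\cdot y^j)_{ij}$. Matrix inequalities are in the positive semidefinite order, and $\circ$ is the entrywise product.

**(A)** The derivatives of any fixed order of our fields are bounded in operator norm, on a slightly enlarged ball, by a constant w.o.p. and in every $L^p$. Maxima and free energies obey Gaussian concentration. By the Lipschitz bound and a volume estimate, a sample at large inverse temperature $\beta$ is w.o.p. within $O(\log\beta/\beta)$ of the maximum.

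**(B)** By polar decomposition, a tuple with Gram matrix $A$ lies within $\|A^{1/2}-B^{1/2}\|$ of a tuple with any prescribed Gram matrix $B$.

**(C)** We use the Ghirlanda–Guerra (GG) perturbation and synchronization ([P1], [P2, Ch. 2–3], [P3]; see [C2, §3] for the self-overlap). Consider a Gibbs measure on $n$-tuples whose log partition function has fluctuations $O(\sqrt N)$. One adds to the exponent an independent Gaussian field of variance $O(N^{2/3})$ and, if $n>1$, a linear function of $R(x,x)$. This perturbation and its gradient are uniformly $o(N)$. For a proportion $1-o(1)$ of its parameters, limits of the array $R_{ab}=R(x_a,x_b)$ have the following properties.

- $R_{aa}=\bar R$ is deterministic. For $a\neq b$, $R_{ab}$ is a fixed continuous function of $\operatorname{tr}R_{ab}$, is symmetric, and satisfies $0\le R_{ab}\le\bar R$.
- The traces are ultrametric.
- Given the overlaps of the first $l$ replicas, $R_{a,l+1}$ has law $\frac1l\big(\operatorname{Law}(R_{12})+\sum_{b\le l,\,b\ne a}\delta_{R_{ab}}\big)$. The conditioning may include bounded functions of these replicas and of the unperturbed disorder.

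These properties determine the array from the law of $R_{12}$. They also imply that, for $\Gamma$ in its support and any $K$, with positive probability $K$ replicas have all pairwise overlaps arbitrarily close to $\Gamma$.

## 2. One replica

Let $\zeta$ be a non-quadratic mixture, and let $e(\zeta,d)$ be its limiting maximum on $|x|^2=d$. After rescaling, [JT, §1.2] (see also [CS]) gives
$$e(\zeta,d)=\min_\phi\frac12\Big[\zeta'(0)\phi(0)+\int_0^d\Big(\zeta''\phi+\frac1\phi\Big)\Big]=\max_\eta\int_0^d\sqrt{\eta''}.\tag{1}$$
Here $\phi\ge0$ is concave and nonincreasing, and $\eta$ is as above with obstacle $\zeta$. The same source gives the following facts.

- Both optimizers are unique, $\phi$ is positive and Lipschitz, and $\eta''=\phi^{-2}$.
- The nondecreasing function $\alpha=-\phi'$ is locally constant off the contact set, and vanishes before the first contact point.
- At positive contact points, $\eta'=\zeta'$ and $\eta''\ge\zeta''$.
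- If $((\zeta'')^{-1/2})''>0$ on $(0,d)$, there are at most two contact points.

Put $z=\phi(d)$ and $a(f)=f'(0)\phi(0)+\int_0^d f''\phi=zf'(d)+\int_0^d\alpha f'$. Whenever $\zeta+f$ is a mixture,
$$e(\zeta+f,d)\le e(\zeta,d)+\tfrac12a(f),\qquad e(\zeta,d)=a(\zeta),\qquad z^2\zeta''(d)\le1.\tag{2}$$
The first relation uses $\phi$ as a trial function. The second is stationarity under scalar multiples of $\phi$.

**Lemma 1.** (i) If $\phi$ is constant, then the contact set is $\{d\}$ and $\zeta'(0)>0$.

(ii) $0$ is a contact point if and only if $\zeta'(0)=0$.

(iii) W.o.p., every $\delta$-maximizer $x$ of the field $H$ with mixture $\zeta$ satisfies $x\cdot\nabla H(x)/d=D+O(\sqrt\delta)$, where $D=z^{-1}+z\zeta''(d)$.

*Proof.* Suppose $\phi$ is constant on $[0,r]$, where $r>0$ is a contact point. Then $\eta-\zeta$ is strictly convex there, with a double zero at $r$. So there is no earlier contact point, and $-\zeta'(0)=(\eta-\zeta)'(0)<0$. This proves (i) and the "if" part of (ii). Conversely, contact at $0$ requires $0=\eta'(0)\ge\zeta'(0)$.

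For (iii), apply (2) with $\zeta+f=\zeta(s\,\cdot)$:
$$H(\sqrt s\,x)\le e(\zeta,d)+\tfrac{s-1}2a(t\zeta')+O((s-1)^2)+o(1).$$
Taking $s=1\pm\sqrt\delta$ gives $x\cdot\nabla H(x)=a(t\zeta')+O(\sqrt\delta)$. The function $t(\zeta'-\eta')$ vanishes at $0$, at $d$ and on the support of $d\alpha$. Hence
$$\int\alpha\,(t\zeta')'=\int\alpha\,(t\eta')'=-\int\phi'\eta'+\int t(1/\phi)'=-z\zeta'(d)+d/z .$$
Thus $a(t\zeta')=dD$. ∎

Put $\xi_r(t)=\xi(r+t)-\xi(r)-\xi'(r)t$ and $E(r,q)=e(\xi_r,q-r)$. Let $\phi_q,\eta_q$ be the optimizers for $E(q)$.

**Lemma 2.** For $0\le r\le q$ we have $E(r)+E(r,q)\le E(q)$, with equality if and only if $r\in T_q$. In that case $T_r=T_q\cap[0,r]$ and, if $r>0$, $\phi_r=\phi_q|_{[0,r]}$.

*Proof.* Let $0<r<q$. Translate the dual optimizer of $E(r,q)$ to $[r,q]$, add the tangent line of $\xi$ at $r$, and glue it to $\eta_r$. The result is $C^1$ and admissible for $E(q)$, which proves the inequality. If equality holds, the glued function is $\eta_q$, so $r\in T_q$.

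Conversely, cutting $\eta_q$ at a contact point produces admissible functions for the two smaller problems. This gives equality, and shows that both pieces are optimal.

The case $r=q$ is trivial. For $r=0$, (1) shows that equality holds exactly when $\gamma_1=0$, and Lemma 1(ii) applies. ∎

## 3. An order on Gram matrices

Fix $n$. The letters $P,P',Q$ denote positive semidefinite $n\times n$ matrices with diagonal entries at most $1$. Realize $P$ as the Gram matrix of vectors $m^i$ in $n$ extra coordinates, extend $H$ to these coordinates, and set
$$H^{P,i}(x)=H(m^i+x)-H(m^i)-\nabla H(m^i)\cdot x,\qquad x\in\mathbb R^N .$$
These fields have covariances $\xi_{P_{ij}}(x\cdot y)/N$. We also allow a formal symbol $P=*$, with $H^{*,i}=H$. It counts as zero in matrix arithmetic.

Let $\mathbf H^P(x)=\sum_iH^{P,i}(x^i)$ and, for $P\le Q$,
$$V(P,Q)=\lim_N\ \mathbb E\max_{R(x,x)=Q-P}\mathbf H^P(x).$$
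By (A) and (B), the expectations are equicontinuous. So any subsequence of $N$ has a further one along which they converge uniformly. We fix such a subsequence until the end of Section 5. Removing boundedly many coordinates does not change $V$, because the law of the maximizer is rotation invariant.

**Lemma 3.** Let $P\ne*$ and fix $K$. The expected maximum of $K^{-1}\sum_{a\le K}\mathbf H^P(v_a)$, over mutually orthogonal tuples $v_a$ with Gram matrix $Q-P$, tends to $V(P,Q)$.

*Proof.* Only the lower bound needs proof. We follow arguments of Latała [T2, §1.4] and Chatterjee [Ch].

Take two copies of $\mathbf H^P$ with correlation $\rho$. Sample from their Gibbs measures at inverse temperature $\beta$, relative to the invariant measure on tuples with Gram matrix $Q-P$. Let $R$ be the overlap of the two samples.

The covariance function is $O(\|R\|^2)/N$. Gaussian interpolation and the rearrangement inequality therefore give, for $\lambda\geq0$,
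$$\partial_\rho\,\mathbb Ee^{\lambda N\|R\|^2}\le C\beta^2\,\partial_\lambda\,\mathbb Ee^{\lambda N\|R\|^2}.$$
So $\mathbb E\exp((\lambda_0-C\beta^2\rho)N\|R\|^2)$ is nonincreasing for small $\rho$. At $\rho=0$ it is bounded for small $\lambda_0$, by independence and rotation invariance. Thus $\mathbb E\|R\|^2\to0$ for some $\rho>0$.

Expand the Gibbs average of $\sum_ix^i\otimes x^i$ in Hermite polynomials of the disorder. This shows that $\mathbb E\|R\|^2$ is a power series in $\rho$ with nonnegative coefficients of bounded sum. It therefore tends to $0$ for every $\rho<1$.

Now sample $v_a$ from the Gibbs measure of $\sqrt\rho\,\mathbf H^P+\sqrt{1-\rho}\,\mathbf H_a$, where the $\mathbf H_a$ are independent copies. The $v_a$ are asymptotically orthogonal, and $\liminf\mathbb E\mathbf H^P(v_a)\ge\sqrt\rho\,(V(P,Q)-o_\beta(1))$. Orthogonalize them by (B), and let $\beta\to\infty$ and $\rho\to1$. ∎

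**Lemma 4.** For $P\le P'\le Q$ with $P'\neq *$, we have $V(P,Q)\ge V(P,P')+V(P',Q)$.

Equality holds if, for all $K$ and $\varepsilon$, with probability not tending to zero there are tuples $x_1,\dots,x_K$ such that, for $a\ne b$,
$$\|R_{aa}-(Q-P)\|\le\varepsilon,\qquad\|R_{ab}-(P'-P)\|\le\varepsilon,\qquad\mathbf H^P(x_a)\ge V(P,Q)-\varepsilon.$$

*Proof.* We use Subag's uniform concentration idea [S2]. For a tuple $m$ with Gram matrix $P'-P$, let
$$Y(m)=\max\ \frac1K\sum_{a\le K}\big[\mathbf H^P(m+v_a)-\mathbf H^P(m)\big].$$
The maximum is over tuples $v_a$ with Gram matrix $Q-P'$ that are orthogonal to $m$ and to each other.

For fixed $m$, the bracket is a copy of $\mathbf H^{P'}(v_a)$ plus a linear term. The linear terms average to $O(K^{-1/2})$. Lemma 3 gives $\mathbb EY(m)=V(P',Q)+O(K^{-1/2})+o(1)$.

The $K$ brackets are uncorrelated, so $\mathbb P(|Y(m)-\mathbb EY(m)|>s)\le2e^{-cKNs^2}$. Two choices $m,m'$ differ by a rotation within $C|m-m'|$ of the identity, so $Y$ is Lipschitz uniformly in $K$. A union bound over a net gives, w.o.p.,
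$$\sup_m|Y(m)-V(P',Q)|=o_K(1).$$
Choosing $m$ to maximize $\mathbf H^P$ proves the inequality. For the equality, use (B) to move the $x_a$ to an exact configuration $m+v_a$, then let $\varepsilon\to0$ and $K\to\infty$. ∎

Put $\mathcal E(Q)=\sum_iE(Q_{ii})$. For a matrix $P$, Lemma 2 gives
$$V(P,Q)\le\sum_iE(P_{ii},Q_{ii})\le\mathcal E(Q)-\mathcal E(P).$$
Also $V(*,Q)\le\mathcal E(Q)$. Write
$$P\prec Q\quad\text{if}\quad P\le Q\ \text{ and }\ V(P,Q)=\mathcal E(Q)-\mathcal E(P).$$
Thus $*\prec Q$ says that $Q$ is a Gram matrix of near-ground states. The relation is closed, and it is transitive by Lemma 4. If $P\prec Q$, a single tuple with Gram matrix $Q-P$ asymptotically maximizes all the fields $H^{P,i}$ on their spheres. If also $P\neq*$, then $P_{ii}\in T_{Q_{ii}}$.

## 4. Rigidity

Say that $i,j$ are *locked* in $P$ if $P_{ii},P_{jj}>0$ and $\xi''(P_{ij})=\sqrt{\xi''(P_{ii})\xi''(P_{jj})}$. Write $P$ as the Gram matrix of $(m^i)$. By the equality case of Cauchy–Schwarz, being locked means
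$$m^j=cm^i,\quad\text{where $c^{p-2}$ is positive and the same for all active }p.\tag{3}$$

### Small steps

**Lemma 5.** Suppose that $P_{ii},P_{jj}>0$ and that $i,j$ are not locked in $P$. If $P\prec P+\Delta$, then $|\Delta_{ij}|\le C_P\|\Delta\|^{5/4}$.

*Proof.* We may assume that $\Delta$ is small and $\Delta_{ii},\Delta_{jj}>0$. We have
$$H^{P,i}(x)=\tfrac12\sqrt{\xi''(P_{ii})}\;x\cdot W_ix+O(|x|^3).$$
Here $W_i,W_j$ are GOE matrices with spectral edge $2$ and correlation $\rho=\xi''(P_{ij})/\sqrt{\xi''(P_{ii})\xi''(P_{jj})}<1$. The normalized simultaneous maximizers $u_i,u_j$ satisfy $u_l\cdot W_lu_l\ge2-C\|\Delta\|^{1/2}$.

By strong convergence of GOE matrices [Sc] and Lehner's formula [L], for every positive definite $2\times2$ matrix $Z$,
$$\lim_N\lambda_{\max}\begin{pmatrix}W_i&sI\\ sI&W_j\end{pmatrix}\le\lambda_{\max}\big(sX+Z^{-1}+(I+\rho X)\circ Z\big),\qquad X=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
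For $Z=I+sX/(1-\rho)$ the right side is $2+O(s^2)$. Testing on $(u_i,u_j)$ gives $s\,u_i\cdot u_j\le C(s^2+\|\Delta\|^{1/2})$. Take $s=\pm\|\Delta\|^{1/4}$. ∎

### Jumps

Call $P\prec Q$ a *jump* if $\Delta=Q-P\ne0$ and no matrix $P'\notin\{P,Q\}$ satisfies $P\prec P'\prec Q$. When $P=*$, this excludes $P'=0$ too.

Discard the indices with $\Delta_{ii}=0$, whose vectors are zero, and put $d_i=\Delta_{ii}$. Let $\zeta_{ij}$ be the covariance functions of the fields $H^{P,i}$. Let $e_i,\phi_i,z_i,\alpha_i,a_i,D_i$ be the objects of Section 2 for $(\zeta_{ii},d_i)$, and put $\ell_i=\phi_i(0)-z_i$. Write $\zeta(R)=\sum_{ij}\zeta_{ij}(R_{ij})$, and let $\zeta'(R),\zeta''(R)$ be the matrices of entrywise derivatives.

**Proposition 6.** For every jump there is $y\ge0$ such that
$$y\,\zeta(\Delta)=\sum_i\int_0^{d_i}\alpha_i\zeta_{ii}',\qquad y\Delta\le\operatorname{diag}(\ell_i).\tag{4}$$
If $P=*$, then $y=0$ and $\Delta_{ij}=z_iz_j\xi'(\Delta_{ij})$.

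*Proof.* Fix $h\in\mathbb R^n$ and an integer $M\ge2$. Let $(X^i)$ be Gaussian fields, independent of $H$, with covariances $f_{ij}(x\cdot y)/N$, where
$$f_{ij}(s)=h_ih_js+\delta_{ij}\frac{d_i}M\Big(\frac s{d_i}\Big)^{M^2}.$$
We let $N\to\infty$, then $\beta\to\infty$, then $M\to\infty$, passing to subsequences freely.

*Step 1: an auxiliary Gibbs measure.* On the product of the spheres $|x^i|^2=d_i$, set
$$U_t(x)=\mathbf H^P(x)+\sqrt t\sum_iX^i(x^i)-\|R(x,x)-\Delta\|^2,\qquad0\le t\le\tau:=\beta^{-1/2}.$$
Consider the Gibbs measure with exponent $N\beta U_t$ plus the perturbation (C). Let $F(t)$ be its expected log partition function divided by $N\beta$. Up to $o_N(1)$, the relation $P\prec Q$ and (2) give
$$F(0)\ge\sum_ie_i-C\frac{\log\beta}\beta,\qquad F(\tau)\le\sum_ie_i+\frac\tau2\sum_ia_i(f_{ii}).$$
Moreover $2F'(t)=\beta\,\mathbb E[f(R_{11})-f(R_{12})]\ge0$.

Apply Markov's inequality jointly in $t$ and the perturbation parameters. We can choose them so that the conclusions of (C) hold and the limiting array satisfies
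$$\beta\,\mathbb E[f(\bar R)-f(R_{12})]\le\sum_ia_i(f_{ii})+o_\beta(1).\tag{5}$$
In particular $\beta\,\mathbb E\|\bar R-R_{12}\|\le C_{M,h}$, because $0\le R_{12}\le\bar R$.

With probability tending to one, a sample is an $o_\beta(1)$-maximizer of $U_t$. So its Gram matrix is $\Delta+o_\beta(1)$, and each $x^i$ is an $o_\beta(1)$-maximizer of $H^{P,i}$.

*Step 2: only two overlap values survive.* Let $\Gamma$ be a limit, as $\beta\to\infty$, of points in the support of $R_{12}$. By (C), the equality criterion of Lemma 4 holds with $P'=P+\Gamma$. Hence $P\prec P+\Gamma\prec Q$. Since we have a jump, $\Gamma\in\{0,\Delta\}$, and $\Gamma=\Delta$ if $P=*$.

Let $\chi_{ab}$ be a smooth function of $\operatorname{tr}R_{ab}$ that equals $0$ near $0$ and $1$ near $\operatorname{tr}\Delta$. For large $\beta$ it takes only these two values on the support. Define
$$y=\lim\beta\,\mathbb E(1-\chi_{12}),\qquad Z=\lim\beta\,\mathbb E\,\chi_{12}(\bar R-R_{12})\ge0 .$$
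If $P=*$, then $y=0$. For every smooth $\Phi$,
$$\beta\,\mathbb E[\Phi(\bar R)-\Phi(R_{12})]\to y\,[\Phi(\Delta)-\Phi(0)]+d\Phi_\Delta(Z).\tag{6}$$
Apply (6) to (5), and to the identity $\mathbb E\mathbf H^P(x)=\beta\,\mathbb E[\zeta(R_{11})-\zeta(R_{12})]$. We obtain
$$h^T(Z+y\Delta)h+M\sum_i(Z_{ii}-z_i)\le\sum_ih_i^2\phi_i(0)+\frac CM,\tag{7}$$
$$y\,\zeta(\Delta)+\operatorname{tr}(\zeta'(\Delta)Z)=\sum_ie_i.\tag{8}$$
Here $\zeta'(\Delta)\ge0$. Also $\zeta(\Delta)>0$, since it is $N$ times the variance of $\mathbf H^P$ and $V(P,Q)>0$. So $y$ is bounded independently of $M$.

*Step 3: a matrix Dyson equation.* Put $\lambda_i=(x_1^i\cdot\nabla_iU_t(x_1)+\beta^{-1})/d_i$. By Lemma 1(iii), $\lambda_i=D_i+o_\beta(1)$ with probability tending to one.

For fixed $w$, the vector field $w-(w\cdot x)x/d_i$ on the sphere has divergence $-(N-1)\,w\cdot x/d_i$. Integrate by parts in $x_1^i$ with $w=x_1^j$ and with $w=x_2^j$, and subtract. (For $w=x_1^i$, use the definition of $\lambda_i$ instead.) This gives
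$$\beta\,\mathbb E\big[\chi_{12}\nabla_iU_t(x_1)\cdot(x_1^j-x_2^j)\big]=\beta\,\mathbb E\big[\chi_{12}\lambda_i(R_{11}-R_{12})_{ij}\big]-\delta_{ij}\mathbb E\chi_{12}+o_N(1).\tag{9}$$
As a matrix, the right side tends to $DZ-I$, where $D=\operatorname{diag}(D_i)$.

On the left side, the quadratic penalty contributes $O(\|\bar R-\Delta\|\,\beta\,\mathbb E\|\bar R-R_{12}\|)\to0$. For the Gaussian part, put
$$B_{ab}=\bar R-R_{ab},\qquad A_{ab}=(\zeta+tf)'(\bar R)-(\zeta+tf)'(R_{ab}).$$
Gaussian integration by parts and symmetrization in replicas $1,2$ turn it into
$$\beta^2\,\mathbb E\,\chi_{12}\big[A_{12}B_{12}-(A_{13}-A_{23})(B_{13}-B_{23})\big].$$
By ultrametricity, $\chi_{12}$ may be replaced by $\chi_{13}\chi_{23}$ in the second term. By the GG identities, the law of $(R_{13},R_{23})$ is an equal mixture of an identical pair and an independent pair. The expression therefore equals
$$\beta\,\mathbb E(1-\chi)\cdot\beta\,\mathbb E[\chi AB]+\beta\,\mathbb E[\chi A]\cdot\beta\,\mathbb E[\chi B].$$
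Since $\chi A\to0$ uniformly, this tends to $(\zeta''(\Delta)\circ Z)Z$. Hence $Z$ is invertible and
$$Z^{-1}+\zeta''(\Delta)\circ Z=D.\tag{10}$$

The same two integrations by parts, with $w=x_1^j$ alone and no cutoff, give
$$\beta\,\mathbb E[\zeta'(\bar R)\bar R-\zeta'(R_{12})R_{12}]\to D\Delta.$$
When $y=0$, (6) and (10) turn this into
$$Z\zeta'(\Delta)Z=\Delta.\tag{11}$$

*Step 4: $Z$ becomes diagonal.* Since $(Z^{-1})_{ii}\ge1/Z_{ii}$, equation (10) gives
$$Z_{ii}^{-1}+\zeta_{ii}''(d_i)Z_{ii}\le z_i^{-1}+\zeta_{ii}''(d_i)z_i.$$
By (2), the function $s\mapsto s^{-1}+\zeta_{ii}''(d_i)s$ is strictly decreasing on $(0,z_i]$. So $Z_{ii}\ge z_i$, and (7) forces $Z_{ii}\to z_i$ as $M\to\infty$.

Any limit of $(Z,y)$ still satisfies (8) and (10), and also (11) if $P=*$. Now (10) gives $(Z^{-1})_{ii}=1/Z_{ii}$ for every $i$, so $Z=\operatorname{diag}(z_i)$.

Since $e_i=a_i(\zeta_{ii})$, equation (8) becomes the identity in (4). In particular, $y$ does not depend on $h$. Finally, (7) gives $y\,h^T\Delta h\le\sum_i\ell_ih_i^2$ for every $h$. ∎

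**Lemma 7.** If $P\prec Q$ is a jump, $P\ne*$, and $\Delta_{ij}\ne0$, then $i,j$ are locked in $Q$.

*Proof.* All $\ell_i$ are positive by Lemma 1(i). Put $L=\operatorname{diag}(\ell_i)-y\Delta\ge0$ and
$$S=\Big(\frac{\zeta_{ij}(\Delta_{ij})}{\Delta_{ij}}\Big)_{ij}=\sum_p\sum_{k=2}^p\gamma_p^2\binom pkP^{\circ(p-k)}\circ\Delta^{\circ(k-1)} .$$
Both $\alpha_i$ and $\zeta_{ii}'$ are nondecreasing. Chebyshev's integral inequality and (4) give
$$\operatorname{tr}(LS)=\sum_i\Big(\frac{\ell_i\zeta_{ii}(d_i)}{d_i}-\int_0^{d_i}\alpha_i\zeta_{ii}'\Big)\le0 .$$
Each summand of $S$ is positive semidefinite, so its range lies in $\ker L$. Also $\dim\ker L\le\operatorname{rank}\Delta$, because $Lu=0$ implies $u=y\operatorname{diag}(\ell_i)^{-1}\Delta u$.

Write $P$ and $\Delta$ as the Gram matrices of mutually orthogonal tuples $(m^i)$ and $(v^i)$. Choose a basis $(b_a)$ of $\operatorname{span}(v^i)$ from among the $v^i$. Fix an active $p\ge3$.

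The summand $k=p$ shows that the tensors $(v^i)^{\otimes(p-1)}$ span a space of dimension at most $\operatorname{rank}\Delta$. So they lie in the span of the linearly independent tensors $b_a^{\otimes(p-1)}$. As $p-1\ge2$, comparing mixed coefficients forces $v^i=w_ib_{a(i)}$, for some class $a(i)$ and some $w_i\neq0$.

It follows that $\ker L$ is spanned by the vectors $u_a=(w_i^{p-1}\mathbf 1_{a(i)=a})_i$. The equation $Lu_a=0$ reads
$$\ell_jw_j^{p-2}\,\mathbf 1_{a(j)=a}=y\,(b_{a(j)}\cdot b_a)\sum_{a(i)=a}w_i^p .$$
Taking $j$ in class $a$ shows that $y\sum_{a(i)=a}w_i^p\ne0$, and that $w_j^{p-2}$ has constant sign on the class. Taking $j$ outside the class then shows that the $b_a$ are orthogonal. So $\Delta_{ij}\ne0$ means that $i$ and $j$ are in the same class.

The summand $k=p-1$ is the Gram matrix of the tensors $m^i\otimes(v^i)^{\otimes(p-2)}$. Its range lies in $\operatorname{span}(u_a)$, so $m^i/w_i$ is constant on each class. Likewise, for any other active $p'$, the summand $\Delta^{\circ(p'-1)}$ shows that $w_i^{p'-p}$ is constant on each class.

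Thus the vectors $m^i+v^i$ and $m^j+v^j$ satisfy (3) with $c=w_j/w_i$. ∎

## 5. Proof of Theorem 1

We show that a matrix $Q$ with diagonal $(q_i)$ satisfies $*\prec Q$ if and only if $Q\in\mathcal T$. This description does not depend on the subsequence defining $V$. The theorem then follows from compactness, (A) and (B).

**Ground state matrices are trees.** Let $*\prec Q$, and assume $Q\neq0$. Take a maximal $\prec$-chain in $\{P:*\prec P\prec Q\}$. It is compact, because $\prec$ is closed. Parametrize it by its trace $s$ and interpolate linearly across the gaps. The resulting path $P(s)$ is increasing, hence Lipschitz. By transitivity and maximality, each gap is a jump.

Let $P_0$ be the least element of the chain. If $\gamma_1=0$, then $\mathbf H^*$ and $\mathbf H^0$ have the same law, so $P_0=0$.

If $\gamma_1\ne0$, the diagonal entries $d_i$ of $P_0$ lie in $T_q$ and so are positive. Thus $*\prec P_0$ is a jump, and Proposition 6 gives $\alpha_i=0$. By Lemmas 1(i) and 2, every $d_i$ equals $d=\min T_q$. Each entry of $P_0$ then solves $t=z^2\xi'(t)$. By (2), $t-z^2\xi'(t)$ is strictly increasing on $[-d,d]$, so every entry equals $d$. All pairs are therefore locked in $P_0$, with $c=1$.

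Fix $i\ne j$. If the pair is locked with ratio $c$ at some point of the chain, the corresponding null vector is also a null vector of all earlier matrices. So at earlier points the pair is either locked with the same ratio or has both diagonal entries zero. Let $s_{ij}$ be the last point of the chain at which the pair is locked, or the initial point if there is none.

We claim that $P_{ij}'(s)=0$ for almost every $s>s_{ij}$.

- On gaps, this is Lemma 7.
- At right accumulation points of the chain with $P_{ii}P_{jj}>0$, it is Lemma 5.
- On the interval where $P_{ii}P_{jj}=0$, the entry $P_{ij}$ vanishes.

Hence $Q_{ij}=P_{ij}(s_{ij})$.

If the pair is never locked, then $\gamma_1=0$ and $Q_{ij}=0\in T_{q_i}\cap T_{q_j}$. Otherwise $|c|=1$. With a field, we showed this above. With two active exponents, it follows from (3). In a pure model without field, it holds because $T_q=\{0,q\}$. By (3), $c=-1$ can occur only if $\xi$ is even. Therefore
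$$|Q_{ij}|=P_{ii}(s_{ij})=P_{jj}(s_{ij})\in T_{q_i}\cap T_{q_j},\qquad\operatorname{sgn}Q_{ij}=c.$$

Suppose $Q_{ik}$ and $Q_{kj}$ are nonzero. At $s=\min(s_{ik},s_{kj})$ both pairs are locked, hence so is the pair $i,j$. Thus
$$|Q_{ij}|\ge P_{kk}(s)=\min(|Q_{ik}|,|Q_{kj}|),\qquad Q_{ij}Q_{ik}Q_{kj}>0 .$$
The signs can consequently be written as $\epsilon_i\epsilon_j$, and $Q\in\mathcal T$.

**Trees are ground state matrices.** In an even model we may first flip signs, so assume that the entries of $Q$ are nonnegative. If they are all equal, take $n$ copies of one ground state.

Otherwise let $r=Q_{ii}$ be the largest entry and let $I=\{j:Q_{ij}=r\}$. By ultrametricity, the rows indexed by $I$ coincide. Let $r'\in T_r$ be their largest entry below $r$, and form $P$ by lowering the $I\times I$ block to $r'$.

By Lemma 2, $P$ is a tree matrix for its own diagonal. The fields $H^{P,j}$, $j\in I$, coincide, so $V(P,Q)=|I|\,E(r',r)$ and $P\prec Q$. This procedure reaches a constant matrix in finitely many steps, and transitivity gives $*\prec Q$. ∎

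## 6. Proof of Theorem 2

### The band decomposition

Fix $\beta$ and write $\mu=\mu_\beta$, $\phi=\beta\hat\mu$, $\eta(t)=\int_0^t\int_0^s\phi^{-2}$ and $q_\beta=\max S_\beta$. Splitting the integral at $r<1$ gives
$$\mathcal P(\mu)=\beta\mathcal P_-(r)+\tfrac12\log(1-r)+\mathcal P_+(r).$$
Here $\mathcal P_-(r)$ is the primal functional in (1) at $\phi|_{[0,r]}$. The term $\mathcal P_+(r)$ is the Crisanti–Sommers functional of the mixture $\xi_r((1-r)\,\cdot)$, evaluated at the image of $\mu$ under $t\mapsto(t-r)_+/(1-r)$. If $F(r)$ denotes the free energy of that mixture, then
$$\mathcal P_-(r)\ge E(r),\qquad\mathcal P_+(r)\ge F(r).\tag{12}$$

**Lemma 8** (compare [S2, HS])**.** We have $S_\beta=T_{q_\beta}$ and, if $q_\beta>0$, $\phi_{q_\beta}=\phi|_{[0,q_\beta]}$. Both relations in (12) are equalities if and only if $r\in S_\beta$.

*Proof.* Add a constant to $\eta$ so that $\min(\eta-\xi)=0$. If $q_\beta=0$, then $\gamma_1=0$ and the first claim is clear. Otherwise $\eta'(q_\beta)=\xi'(q_\beta)$, and two integrations by parts give
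$$\xi'(0)\phi(0)+\int_0^{q_\beta}(\xi''-\eta'')\phi=\beta\int(\eta-\xi)\,d\mu=0 .$$
So $\phi$ and $\eta$ have the same value in (1). Both are optimal, which proves the first claim.

If $r\in S_\beta$, the equalities in (12) follow from Lemma 2 and the characterization of Crisanti–Sommers minimizers.

Conversely, assume both equalities. If $r=0$, the first gives $\gamma_1=0$, and so $0\in S_\beta$ by Lemma 1(ii). If $r>0$, the first shows that $\eta-\eta_r$ is constant on $[0,r]$. Hence $r$ minimizes $\eta-\xi$ on $[0,r]$, and $\eta'(r)=\xi'(r)$.

The second equality shows that the image of $\mu$ is optimal for a model without field. For that model $0$ belongs to the set $S_\beta$. Undoing the change of variables, this says that $r$ minimizes $\eta-\xi$ on $[r,1)$. ∎

For $k\ge2$ define
$$O(m,\sigma)=\frac{\nabla^kH(m)[(\sigma-m)^{\otimes k}]}{k!},\qquad g_{r,k}(t)=\frac{\xi^{(k)}(r)}{k!}(t-r)_+^k,\qquad\omega=\beta\Big(g_{r,k}(1)-\int g_{r,k}\,d\mu\Big).$$
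An *$(r,K)$-simplex* is a family of $K$ unit vectors $\sigma_a$ with pairwise overlaps within $1/K$ of $r$. Let $\bar\sigma$ be its barycenter.

**Lemma 9.** Fix $r\in[0,1]$, $k$ and $\varepsilon$. For large $K$, w.o.p. the following hold outside a set of $G_\beta^{\otimes K}$-measure at most $e^{-N}$. If $r\notin S_\beta$, there is no $(r,K)$-simplex. If $r\in S_\beta$, every $(r,K)$-simplex satisfies
$$H(\bar\sigma)\ge E(r)-\varepsilon,\qquad\frac1K\sum_a|O(\bar\sigma,\sigma_a)-\omega|\le\varepsilon .$$

*Proof.* For $r=1$, use a volume bound. For $r<1$, take a $1/K$-net of the sphere $|m|^2=r$, of size at most $(CK)^N$. Let $\mathcal B(m)$ be the set of simplices whose barycenter has $m$ as its nearest net point. On $\mathcal B(m)$ we have $|\bar\sigma-m|=o_K(1)$ and $\sigma_a\cdot m=r+O(1/K)$.

For $0\le s\le1$ and $s_a=\pm s$, put
$$X=\frac1K\sum_a\big[H(\sigma_a)-H(m)-\nabla H(m)\cdot(\sigma_a-m)+s_aO(m,\sigma_a)\big].$$
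Distinct brackets have covariance $O(1/(KN))$, because $m$, $\sigma_a-m$ and $\sigma_b-m$ are orthogonal up to $O(1/K)$. So $\operatorname{Var}X=O(1/(KN))$. By a union bound, w.o.p.
$$Y=\frac1{KN}\log\int_{\mathcal B(m)}e^{KN\beta X}\le\mathbb EY+o_K(1)$$
simultaneously for all net points and all signs.

Dropping the constraints between replicas factorizes the integral over bands. Hence
$$\mathbb EY\le\tfrac12\log(1-r)+\frac1K\sum_aF(r,s_a)+o_K(1).$$
Here $F(r,s)$ is $F(r)$ with the degree $k$ coefficient of the mixture multiplied by $(1+s)^2$. The trial measure above gives $F(r,s)\le\mathcal P_+(r)+\beta(s+s^2/2)\omega$.

The linear terms in $X$ average to $o_K(1)$. Dividing by the partition function, we get
$$\frac1{KN}\log\int_{\mathcal B(m)}e^{N\beta\sum_as_a(O(m,\sigma_a)-\omega)}\,dG_\beta^{\otimes K}\le\beta\,(H(m)-E(r))+Cs^2+o_K(1).$$
If $r\notin S_\beta$ and $s=0$, Lemma 8 improves the right side by a fixed positive amount.

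Since $H(m)\le E(r)+o(1)$, taking $s=0$, or $s$ small with $s_a$ of the sign of $O-\omega$, bounds each exceptional part of $\mathcal B(m)$ by $2^Ke^{-cKN}$. The constant $c$ does not depend on $K$. Now sum over the net. ∎

### From rare events to ground states

Call a sequence of samples of $H$, along a subsequence of $N$, *typical* if it eventually lies in each of a fixed countable family of w.o.p. events. We include the bounds (A), concentration of the constrained maxima uniformly in the Gram matrix, and Lemma 9. For each $\varepsilon=1/j$, countably many $r$ suffice in Lemma 9, because the intervals $|t-r|<1/K$ have countable subcovers of $S_\beta$ and of its complement. By a diagonal argument, events of probability $e^{-o(N)}$ contain a typical sequence.

For a typical sequence, call $m=m_N$ a *ground state of level $q$* if $|m|^2\to q$ and $H(m)\to E(q)$. Section 5 applies to the limiting Gram matrices of ground states.

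The next lemma is an increment argument in the spirit of the mean-field decompositions of [E].

**Lemma 10.** Fix a typical sequence and sets $A$ with $\mathbf G(A)=e^{-o(N)}$. Along a subsequence there are sets $A'\subset A$ such that, under $\mathbf G(\cdot\mid A')$:

- each mean $m^i=\mathbb E\sigma^i$ is a ground state with level in $S_{\beta_i}$;
- $\mathbb E\,\sigma^i\cdot\sigma^j=m^i\cdot m^j+o(1)$ for $i\ne j$.

*Proof.* Among all subsequences and all subsets $A'$ of mass $e^{-o(N)}$, maximize $\lim\sum_i|m^i|^2$. A diagonal argument shows that the maximum is attained.

Let $Y$ be a function of $\sigma=(\sigma^i)$ with $e^{o(N)}$ values. Up to conditional probability $1/N$, its level sets are competitors. So $\mathbb E|\mathbb E[\sigma\mid Y]|^2\le|m|^2+o(1)$, that is,
$$\mathbb E\,\big|\mathbb E[\sigma\mid Y]-m\big|^2\to0.\tag{13}$$

Take $Y$ to be the projection of $\sigma^i$ on the top eigenvector of its covariance, rounded to precision $1/N$. Then (13) shows that this covariance tends to $0$ in operator norm. Independent copies of $\sigma^i$ therefore have overlaps tending to $q=\lim|m^i|^2$.

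The joint law of $K$ copies has density at most $e^{o(N)}$ with respect to $G_{\beta_i}^{\otimes K}$. Their barycenter is within $O(K^{-1/2})$ of $m^i$. Lemma 9 shows that $q\in S_{\beta_i}$ and that $m^i$ is a ground state.

Now let $b=\mathbb E[\sigma^i\mid\sigma^j]$. Except with probability $1/N$, it is the mean of a measure whose density with respect to $G_{\beta_i}$ is at most $e^L:=N/\mathbf G(A')$. For a standard Gaussian vector $g$ and $s>0$, every such mean satisfies
$$s\,g\cdot b\le L+\log\int e^{s\,g\cdot\sigma}\,dG_{\beta_i}.$$
The right side has expectation at most $L+s^2/2$. So the set of these means has Gaussian width at most $\sqrt{2L}=o(\sqrt N)$. By Sudakov's inequality, it has an $o(1)$-net of size $e^{o(N)}$.

Take $Y$ to be the net point nearest to $b$. Then (13) gives $\mathbb E|b-m^i|^2\to0$. Finally, $\mathbb E\,\sigma^i\cdot\sigma^j=\mathbb E\,b\cdot\sigma^j=m^i\cdot m^j+o(1)$. ∎

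**Proof of Theorem 2(a).** If it fails, there are a typical sequence and sets of mass $e^{-o(N)}$ on which the Gram matrix converges uniformly to some $Q\notin\mathcal T$. By Lemma 10, the off-diagonal entries of $Q$ are overlaps of ground states with levels $q_i\in S_{\beta_i}$. By Lemmas 2 and 8, these levels satisfy the hypothesis of Theorem 1, and $T_{q_i}\subset S_{\beta_i}$. So $Q\in\mathcal T$, a contradiction. ∎

**Proof of Theorem 2(b).** By Theorem 1(b), choose $\delta$-ground states $m^i$ of levels $q_{\beta_i}$ with overlaps $Q_{ij}$.

We use the following result of Subag [S2, §1.1–1.2]. Suppose that equality holds in (12), and that $K\to\infty$ and $\kappa\to0$ slowly enough. Then w.o.p., uniformly over $|m|^2=r$, the set of $K$-tuples for which $m,\sigma_1-m,\dots,\sigma_K-m$ have pairwise inner products $O(\kappa)$ has $G_\beta^{\otimes K}$-mass at least $\exp(KN[\beta H(m)-\beta E(r)-\delta])$.

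Take the product of these sets for $m^1,\dots,m^n$. On it, near-orthogonality implies that $(\sigma^1_{a_1},\dots,\sigma^n_{a_n})$ has Gram matrix within $\varepsilon$ of $Q$ for all but a fraction $o(1)$ of the choices $(a_1,\dots,a_n)$. So one of the $K^{n-1}$ cyclic diagonals of $\{1,\dots,K\}^n$ contains at least $K/2$ good choices.

The choices on a diagonal are independent samples from $\mathbf G$. The probability $\pi$ in the statement therefore satisfies $K^{n-1}2^K\pi^{K/2}\ge e^{-C\delta KN}$. Take $\delta$ small. ∎

**Corollary 11.** Fix $r\in S_\beta\setminus\{0\}$ and $\varepsilon>0$. There are $\delta,c>0$ such that w.o.p. the following holds for all $(\sigma^1,\sigma^2)$ outside a set of $G_\beta^{\otimes2}$-measure at most $e^{-cN}$. For all $\delta$-ground states $m,m'$ of level $r$, the Gram matrix of $(\sigma^1,\sigma^2,m,m')$ is within $\varepsilon$ of a tree matrix for $(S_\beta,S_\beta,T_r,T_r)$.

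*Proof.* For fixed $s>0$, (2) gives $\mathbb E_g\max_{|m|^2=r}(H(m)+s\,g\cdot m/\sqrt N)\le E(r)+Cs^2$ w.o.p. Add these events, for rational $s$, to the definition of typical. Then the $o(1)$-ground states have Gaussian width $o(\sqrt N)$, and so have an $o(1)$-net of size $e^{o(N)}$.

In a counterexample sequence we may therefore fix $m,m'$ and the limiting Gram matrix by the pigeonhole principle, keeping mass $e^{-o(N)}$. Lemma 10 and Theorem 1 give a contradiction as before. ∎

## 7. Proof of Theorem 3

Write $G=G_\beta$, $\mu=\mu_\beta$ and $R_{ab}=\sigma^a\cdot\sigma^b$. We will prove that every limiting array satisfies
$$n\,\mathbb E\,\psi\,g(|R_{1,n+1}|)=\mathbb E\psi\int g\,d\mu+\sum_{l=2}^n\mathbb E\,\psi\,g(|R_{1l}|)\tag{14}$$
for all $n\ge1$, all continuous $g$, and all continuous functions $\psi$ of the overlaps of the first $n$ replicas.

For $r\in S_\beta\setminus\{0\}$ and $k\ge2$, let $\Sigma(\sigma)=\{m:|m|^2=m\cdot\sigma=r\}$ and
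$$B_{r,k}(\sigma)=1\wedge\min_{m\in\Sigma(\sigma)}\big(|H(m)-E(r)|+|O(m,\sigma)-\omega|\big).$$
This is small when $\sigma$ has a suitable ancestor of level $r$. It is Lipschitz in $H$ for the $C^k$ norm.

Below, $\nu$ is either $G$, or $G$ reweighted by $\exp(N^{3/4}B_{r_0,k_0})$ and by the perturbation (C). With probability tending to one, its density with respect to $G$ is at most $e^{o(N)}$. So it neglects the exceptional sets of Section 6.

**Lemma 12.** Under $\mathbb E\nu^{\otimes\infty}$, (14) holds in the limit for $g=t^p$ with $p$ active. If $B_{r,k}(\sigma^1)\to0$ in probability, it also holds for $g=g_{r,k}$.

*Proof.* Replace $\gamma_p$ by $(1+s)\gamma_p$ and use $\mu$ as a trial measure. Chernoff's bound then shows that $H_p(\sigma)$ concentrates exponentially under $G$ at $\beta\gamma_p^2(1-\int t^p\,d\mu)$. Gaussian integration by parts in $\mathbb E\,\psi H_p(\sigma^1)$ gives the first claim. The Lipschitz weight $N^{3/4}B_{r_0,k_0}$ contributes only $O(N^{-1/4})$. Absolute values may be inserted because, by Theorem 2, limiting overlaps are nonnegative unless $\xi$ is even.

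For the second claim, given $\sigma^1$, sample $m,m'$ independently from $\Sigma(\sigma^1)$ with density proportional to $e^{NbH}$. We let $N\to\infty$ and then $b\to\infty$.

With probability tending to one, $m$ and $m'$ are $o_b(1)$-ground states, and so is the minimizer defining $B_{r,k}(\sigma^1)$. By Corollary 11, these three points are within $o_b(1)$ of each other, and
$$m\cdot\sigma^l=\operatorname{sgn}(R_{1l})\min(r,|R_{1l}|)+o_b(1).$$
In particular, $O(m,\sigma^1)=\omega+o_b(1)$.

For fixed arguments, $N$ times the covariance of $O(m,\sigma^1)$ and $H(v)$ is
$$\Gamma(v)=\xi^{(k)}(m\cdot v)\,\big((\sigma^1-m)\cdot v\big)^k/k!.$$
So $\Gamma(\sigma^l)=g_{r,k}(|R_{1l}|)+o_b(1)$. Gaussian integration by parts gives
$$\mathbb E\,\psi\,O(m,\sigma^1)=\beta\,\mathbb E\,\psi\Big[\sum_{l\le n}\Gamma(\sigma^l)-n\Gamma(\sigma^{n+1})\Big]+b\,\mathbb E\,\psi\,[\Gamma(m)-\Gamma(m')]+O(N^{-1/4}).$$

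We have $\Gamma(m)=0$. Since $(\sigma^1-m)\cdot m'=|m-m'|^2/2$, we also have $|\Gamma(m')|\le C|m-m'|^4$. The same integration by parts for $\mathbb EH_p(m)$ gives $b\,\mathbb E[r^p-(m\cdot m')^p]\le C$. As $|m-m'|=o_b(1)$ with probability tending to one, it follows that $b\,\mathbb E|m-m'|^4\to0$. What remains is (14). ∎

**Lemma 13.** Let $A\subset S_\beta$ be closed. Let $\lambda$ be a signed measure on $S_\beta$ of total mass zero that is nonnegative off $A$. If $\lambda$ annihilates $t^p$ for all active $p$, and $g_{r,k}$ for all $r\in A\setminus\{0\}$ and $k\ge2$, then $\lambda=0$.

*Proof.* Suppose that only one $p$ is active, or that no active $p$ exceeds $3$. Then $((\xi'')^{-1/2})''>0$, so $S_\beta$ has at most two points and one moment suffices.

Otherwise two exponents $p<p'$ are active, and $\xi^{(k)}(r)>0$ for $r>0$ and $k=2,3,4$. Put $u(x)=\int(t-x)_+\,d\lambda(t)$. It is continuous, and convex on every interval whose interior avoids $A$. For $r\in A_+=(A\setminus\{0\})\cup\{1\}$, it is orthogonal to all quadratic polynomials on $[r,1]$.

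Hence $u$ vanishes at accumulation points of $A_+$. It also vanishes on each gap of $A_+$, since a convex function changes sign at most twice. So $u=0$ on $[r_1,1]$, where $r_1=\inf A_+$.

On $[0,r_1]$, the function $u$ is convex and vanishes at $r_1$, so it changes sign at most once. It is orthogonal to $x^{p-2}$ and $x^{p'-2}$, so it vanishes there too. Thus $\lambda=0$ away from $0$, and its total mass is zero. ∎

**Lemma 14.** If $r_0\in\operatorname{supp}\mu\setminus\{0\}$ and $k_0\ge2$, then $B=B_{r_0,k_0}\to0$ in probability under $\mathbb EG$.

*Proof.* Suppose $\mathbb EG(B>\varepsilon)>\varepsilon$ along a subsequence. Then $\log\int e^{N^{3/4}B}\,dG\ge\varepsilon N^{3/4}-C$ with probability bounded below. This quantity has fluctuations $O(\sqrt N)$. The perturbation (C) changes restricted log partition functions by $O(N^{2/3})$ in probability. So the reweighted measure satisfies
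$$\mathbb E\nu(B>\varepsilon/2)\to1.\tag{15}$$

Choose the perturbation parameters as in (C), and let $\tilde\mu$ be a limiting overlap law. By Theorem 2 it is supported in $S_\beta$.

Take $r\in\operatorname{supp}\tilde\mu\setminus\{0\}$. The event that $K$ replicas form an $(r,K)$-simplex has positive limiting probability. (Shrink the tolerance slightly, if needed, to avoid atoms.) By Lemma 9 and exchangeability, the conditional mean of $B_{r,k}(\sigma^1)$ on this event is $o_K(1)$, since $\bar\sigma$ is within $o_K(1)$ of each $\Sigma(\sigma_a)$.

The GG identities remain valid given $B_{r,k}(\sigma^1)$, and together with ultrametricity they determine the law of the array. So in the limit $B_{r,k}(\sigma^1)$ is independent of this event. Hence $B_{r,k}\to0$ under $\mathbb E\nu$, for every such $r$ and every $k$.

Apply Lemma 12 with $n=1$, and then Lemma 13 with $\lambda=\mu-\tilde\mu$ and $A=\operatorname{supp}\tilde\mu$. We get $\tilde\mu=\mu$. But then $r_0\in\operatorname{supp}\tilde\mu$, so $B\to0$ under $\mathbb E\nu$. This contradicts (15). ∎

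**Conclusion.** Take any limiting array under the unperturbed measure $G$, and let $A=\operatorname{supp}\mu$. By Lemmas 12 and 14, (14) holds for all the test functions of Lemma 13.

Taking $n=1$ and $\lambda=\operatorname{Law}(|R_{12}|)-\mu$ gives $|R_{12}|\sim\mu$. For general $n$ and $\psi$, the difference of the two sides of (14) is then $\int g\,d\lambda$, for a signed measure $\lambda$ of mass zero supported on $A$. By Lemma 13, $\lambda=0$.

So $(|R_{ab}|)$ satisfies all the GG identities, has marginal $\mu$, and is ultrametric by Theorem 2. It is therefore the Ruelle cascade array [P2, Ch. 2].

If $\xi$ is not even, then $R_{ab}\ge0$ by Theorem 2. If $\xi$ is even, Theorem 2 gives $R_{ab}=\epsilon_a\epsilon_b|R_{ab}|$ for some signs. Invariance under flipping each replica allows these signs to be taken independent and fair. ∎
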